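\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Lc}{\mathcal L}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Sharp space regularity for Vlasov--Poisson]{On the sharp space regularity for uniqueness in the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the Sobolev threshold for uniqueness in the three-dimensional Vlasov--Poisson system, among non-negative compactly supported solutions that lie in every $L^r$, $r<\infty$. Data with $H^s$ regularity in space, $s>1$, have exactly one local solution, and no regularity in velocity is needed. For every $s<1$, each smooth datum is a limit in $H^s$ of data that have a continuum of solutions in $C([0,T];H^s)$. In $W^{s,p}$, $2\le p<\infty$, the threshold is $s=2/p$. The results hold for both signs of the interaction and involve no external force.
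\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for the Vlasov--Poisson system in $\R^3\times\R^3$,
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\pa_t f+v\cdot\na_x f+E[f]\cdot\na_v f=0,\qquad f|_{t=0}=f_0\ge0,\\
&E[f]=K*\rho[f],\qquad \rho[f]=\int_{\R^3} f\,dv,\qquad K(x)=\gamma\frac{x}{|x|^3}.
\end{aligned}\right.
\end{equation}
It describes a plasma if $\gamma=1$ and a self-gravitating system if $\gamma=-1$.

The force depends on $f$ only through an average in velocity, so regularity in $x$ and regularity in $v$ play different roles. For a class of Vlasov equations that includes the Poisson coupling, Han-Kwan \cite{HK} proved that extra derivatives in $x$ of a regular datum pass to the moments of the solution, although in general they do not pass to the solution itself. Baradat, Ertzbischoff and Han-Kwan \cite{BEH} construct local solutions from data that are regular in $x$ and rough in $v$. This leads to the following question: \emph{how much regularity in space does a datum need in order to determine the solution?}

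For compactly supported data, the known results go in one direction. Smooth data have global classical solutions \cite{Pfa,LP}. Uniqueness holds for bounded data \cite{Rob}, and more generally when $\rho[f]$ is bounded \cite{Loe} or has very mild singularities \cite{Miot,CISS}. Jeong and Tae \cite{JT} used averaging lemmas to prove local well-posedness in $H^s(\R^6)$ for $s>5/4$, which allows unbounded data. They pointed out that no ill-posedness result in Sobolev spaces seemed to be known, and left the sharpness of their exponent open. Tae \cite{Tae} obtained the range $s>5/(2p)$ in $H^{s,p}$, $p\ge 2$. Related results in mixed Lebesgue norms are in \cite{Ng,CJNT}.

Non-uniqueness has been proved recently in other settings. Iacobelli \cite{Ia} treated a forced equation in one dimension. The work closest to ours is that of Huang, Wu and Xiong \cite{HWX}. They construct two solutions of \eqref{VP} from a bounded datum with unbounded support, and show that Miot's condition on the growth of the velocity moments is sharp. There, uniqueness fails because of particles of arbitrarily high speed, and their theorems assert no regularity of the datum.

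In this paper we answer the question above, except at the endpoint: the threshold is one derivative in $L^2$, and $2/p$ derivatives in $L^p$ for $2\le p<\infty$. The exponent has a geometric meaning. The free trajectories of speed about one that meet a given ball of radius $\ell$ within unit time fill a volume $\ell^2$ of phase space. A distribution of height $A$ on this set keeps the density of order $A$ in the ball, and its $W^{s,p}$ norm is about $A\ell^{2/p-s}$. We show that when $s>2/p$, no solution can concentrate in this or any other way. When $s<2/p$, such beams are small in norm, and we use them to amplify perturbations coming from arbitrarily small scales.

\section{Main results}

\subsection{The class of solutions}
Let $\Lc$ be the set of non-negative, compactly supported functions on $\R^6$ that belong to $L^r$ for every $r<\infty$.

\begin{definition}\label{def-sol}
A \emph{solution} on $[0,T]$ with datum $f_0\in\Lc$ is a non-negative function $f$, compactly supported in $[0,T]\times\R^6$, that belongs to $C([0,T];L^r)$ for every $r<\infty$ and satisfies \eqref{VP} in the sense of distributions.
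\end{definition}

The field of a solution is bounded and continuous, and its gradient is in $L^\infty_tL^r_x$ for $1<r<\infty$. By the DiPerna--Lions theory \cite{DPL}, every solution is therefore renormalized and is transported by a measure-preserving flow. We write $W^{s,p}$ for the Sobolev--Slobodeckij spaces, and $H^s=W^{s,2}$.

\subsection{Statement of the main results}
For $0<\sigma<1$, set
$$\mathcal E_\sigma:=\{(s,p):\ 1\le p<\infty,\ 0\le s<\min(\sigma,2/p)\}.$$
Our main theorem is the following.

\begin{theorem}\label{thm1}
Let $\gamma=\pm1$, $0<\sigma<1$, and let $\bar f_0\in C_c^\infty(\R^6)$ be non-negative. There is a sequence of data in $\Lc$ that converges to $\bar f_0$ in $W^{s,p}(\R^6)$ for all $(s,p)\in\mathcal E_\sigma$, and such that each of these data has, on some interval $[0,T]$, a continuum of solutions with the following properties.
\begin{itemize}
\item They belong to $C([0,T];W^{s,p}(\R^6))$ for all $(s,p)\in\mathcal E_\sigma$.
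\item $\rho[f]$ and $\na_xE[f]$ are bounded on $[t_0,T]\times\R^3$ for every $t_0>0$.
\item Any two of them differ at every time $t\in(0,T]$.
\end{itemize}
\end{theorem}

The second theorem shows that the exponent $2/p$ cannot be improved, even if regularity is required in space only.

\begin{theorem}\label{thm2}
Let $\gamma=\pm1$, $2\le p<\infty$ and $s>2/p$. Let $f_0\in L^p(\R^3_v;W^{s,p}(\R^3_x))$ be non-negative and compactly supported. There are $T>0$ and a compactly supported distributional solution $f\in C([0,T];L^p)$ of \eqref{VP} such that
$$\rho[f],\ \na_xE[f]\in L^2(0,T;L^\infty).$$
If moreover $f_0\in\Lc$, then $f$ is the only solution on $[0,T]$ in the sense of Definition~\ref{def-sol}.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Both theorems refer to the same class of solutions. For $2\le p<\infty$, local uniqueness holds on all of $\Lc\cap W^{s,p}$ if $s>2/p$, and fails on a dense subset if $s<2/p$.
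\item In Theorem~\ref{thm2}, the competing solution is not assumed to have any regularity, or a bounded density.
\item The data of Theorem~\ref{thm1} are unbounded, as they must be by \cite{Rob}. Thus $L^\infty$ cannot be replaced by $\bigcap_{r<\infty}L^r$ in Robert's theorem.
\item We do not treat the endpoint $s=2/p$, or other dimensions.
\end{itemize}
\end{remark}

\subsection{Overview of the proof}\leavevmode

\medskip
\noindent{\bf A. Uniqueness.}
As in the introduction of \cite{HK} and in \cite{BEH}, we label particles by their initial velocity, so that only space regularity is seen. The density at a point is then an integral of $f_0$ over a surface, and surfaces that correspond to different times are transverse. An overlap argument in the style of C\'ordoba \cite{Cor} bounds the density. We compare with an arbitrary solution in the uniform distance between flows, as in \cite{HJ}, by applying the same bound to local $L^p$ averages of $f_0$.

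\medskip
\noindent{\bf B. A cascade of amplifiers.}
The architecture of the counterexample is the same as in \cite{HWX}. At level $n$, a beam of fast particles creates a field whose flow is a horseshoe. The horseshoe amplifies any displacement of a slow packet of particles. The displaced packet acts as a dipole on the packet of level $n-1$, which is then amplified in turn. We build $N$ levels, perturb the last one, and let $N\to\infty$. Outward cascades of this kind have also been used for fluids \cite{HQSZ}.

\medskip
\noindent{\bf C. Reaching the threshold.}
The new difficulty is that amplification and regularity work against each other. Suppose that the horseshoe runs for $J$ periods, and that in each period it expands by $M$ and retains a fraction $c$ of the particles. A packet of height $\eps$ that survives must oscillate at scale $M^{-J}$. Up to powers of its size, its $C^\sigma$ norm is $\eps M^{\sigma J}$, while the gain of one level is $\eps(cM)^J$. We need the first to be small and the second to be large, so we need $c\gg M^{\sigma-1}$.

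We therefore construct horseshoes in which $M$ is arbitrarily large and $c$ is \emph{independent of $M$}. We obtain them by harmonic approximation, a tool used by Glass \cite{Gl} in the control theory of \eqref{VP}. A shooting argument then gives a continuum of solutions. Finally, the obvious bound on the gradient of a displaced packet is $\eps M^{2J}$, which would give only half of the regularity. We recover the other half by showing that the two linearized flows are almost aligned.

\subsection{Content of the rest of the paper}
Theorem~\ref{thm2} is proved in Section~\ref{sec-lwp}. The horseshoes are built in Section~\ref{sec-horse} and placed inside an exact solution in Section~\ref{sec-ref}. Sections~\ref{sec-amp} and~\ref{sec-reg} study the perturbed solutions, and Section~\ref{sec-end} concludes.

Given a force field $F$, we write $z=(x,v)$ and denote by $Z(t';t,z)=(X,V)(t';t,z)$ the state at time $t'$ of the trajectory of $\ddot X=F(t,X)$ that is at $z$ at time $t$.

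\section{Local well-posedness}\label{sec-lwp}

\subsection{Estimates for the Coulomb kernel}
We use two classical inequalities (see \cite{Rein}): for any $r>0$,
\begin{gather}
\||x|^{-2}*\rho\|_\infty\le C\|\rho\|_1^{1/3}\|\rho\|_\infty^{2/3},\label{K0}\\
|\na(K*\rho)(x)|\le C\Big(|\rho(x)|+r\Lip\rho+\int_{|x'-x|\ge r}\frac{|\rho(x')|}{|x-x'|^3}\,dx'\Big).\label{K1}
\end{gather}
Next, let $\rho,\tilde\rho$ be the images of a finite measure $\mu$ by maps $X,\tilde X$ with $|\tilde X-X|\le\delta$. The mean value theorem on the set $|X-x|\ge2\delta$ gives
\begin{multline}\label{K2}
|K*(\tilde\rho-\rho)(x)|\le C\delta\int_{|x'-x|\ge2\delta}\frac{\rho(x')}{|x-x'|^3}\,dx'\\
+\int_{|X-x|\le2\delta}\big(|x-X|^{-2}+|x-\tilde X|^{-2}\big)\,d\mu.
\end{multline}
If $\rho,\tilde\rho\le A$, then by \eqref{K0} the last integral is at most
\begin{equation}\label{K3}
C\delta A^{2/3}\sup_{B(x,2\delta)}\rho^{1/3}.
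\end{equation}

\subsection{A maximal estimate for the density}
Let $(\Delta_j)_{j\ge0}$ be an inhomogeneous Littlewood--Paley decomposition in $x$, and set
$$\|h\|_{s,p}:=\sup_j2^{js}\|\Delta_jh\|_{L^p(\R^6)}.$$
This norm is controlled by that of $L^p_vW^{s,p}_x$. For $0<s<1$ it is equivalent to $\|h\|_p+\sup_y|y|^{-s}\|h(\cdot+y,\cdot)-h\|_p$.

\begin{lemma}\label{lem-max}
Let $2\le p<\infty$, $0<\theta<\min(1,s-2/p)$ and $T\le1$. Assume that $\int_0^T\|F\|_{C^{1,\theta}}\,dt\le c_0$, where $c_0$ is a small absolute constant. If $h$ is supported in $\{|v|\le R\}$, then $\rho_h(t,x):=\int h(Z(0;t,x,v))\,dv$ satisfies
$$\|\rho_h\|_{L^p(0,T;C^\theta)}\le C_{R,s,p,\theta}\|h\|_{s,p}.$$
\end{lemma}

\begin{proof}
The variational equation and Gronwall's lemma give
\begin{equation}\label{twist}
|D_xX-I|\le\tfrac14,\qquad |D_vX(t';t,\cdot)-(t'-t)I|\le\tfrac14|t'-t|,\qquad \|D_zZ\|_{C^\theta}\le C.
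\end{equation}
Hence $y\mapsto X(t;0,y,w)$ has an inverse $Y(t,\cdot,w)$, whose Jacobian is bounded in $C^\theta_x$, and
$$\rho_h(t,x)=\int h(Y(t,x,w),w)\det D_xY\,dw.$$
Fix $j$ and put $r=2^{-j}$, $h_j=\Delta_jh$ and $g_j=|h_j|*_xr^{-3}(1+|x|/r)^{-4}$. Then $|h_j|+r|\na_xh_j|\le Cg_j$, and $g_j$ changes by a bounded factor when $x$ moves by $O(r)$. Therefore
$$\|\rho_{h_j}(t)\|_{C^\theta}\le Cr^{-\theta}\sup_x\int g_j(Y(t,x,w),w)\,dw\le Cr^{-\theta}\sup_x\,r^{-3}\int_{\mathcal T(t,x)}g_j,$$
where $\mathcal T(t,x)=\{(y,w):|w|\le R,\ |X(t;0,y,w)-x|\le r\}$.

The flow preserves volume. Computing in the variables at time $t$, and using \eqref{twist}, we find
$$|\mathcal T(t,x)\cap\mathcal T(t',x')|\le Cr^3\min\big(1,r^3|t-t'|^{-3}\big).$$
For a measurable choice of $x(t)$, let $Ag(t)=r^{-3}\int_{\mathcal T(t,x(t))}g$. The kernel of $AA^*$ is at most $Cr^{-3}\min(1,r^3|t-t'|^{-3})$, so $\|A\|_{L^2\to L^2}\le Cr^{-1}$ by Schur's test. Also $\|A\|_{L^\infty\to L^\infty}\le C$. By interpolation $\|A\|_{L^p\to L^p}\le Cr^{-2/p}$, uniformly in the choice of $x(t)$. Thus
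$$\|\rho_{h_j}\|_{L^p(0,T;C^\theta)}\le C2^{j(\theta+2/p-s)}\|h\|_{s,p},$$
and we can sum over $j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm2}}
\emph{Existence.} Mollify $f_0$ and consider the corresponding global classical solutions \cite{Pfa,LP}. We have $\|E\|_{C^{1,\theta}}\le C(\|\rho\|_1+\|\rho\|_{C^\theta})$. As long as $\int_0^t\|E\|_{C^{1,\theta}}\le c_0$, Lemma~\ref{lem-max} bounds this integral by $Ct^{1/2}$. By continuity, the lemma applies on an interval $[0,T]$ independent of the mollification.

By Ascoli's theorem, a subsequence of the flows and of their inverses converges locally uniformly. The solutions then converge in $C([0,T];L^p)$ to a distributional solution $f$. Its field $E$ satisfies the hypothesis of Lemma~\ref{lem-max}, we have $\rho,\na E\in L^2(0,T;L^\infty)$, and $f$ is transported by the flow $Z(t,z)=Z(t;0,z)$ of $E$. If $f_0\in\Lc$, it is a solution in the sense of Definition~\ref{def-sol}.

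\emph{Uniqueness.} Let $f_0\in\Lc$. By H\"older's inequality between $L^p$ and $L^r$ with $r$ large, $\|f_0\|_{s/2,p_1}$ is finite for $p_1$ slightly smaller than $2p$. So we may assume that $\|f_0\|_{s,p}<\infty$ with $p>3$ and $2/p<s<1$, and we decrease $\theta$ accordingly.

Let $\tilde f$ be another solution, with field $\tilde E$ and flow $\tilde Z$. Since $\na E\in L^1L^\infty$, for almost every $z$ we have
$$|\tilde Z(t,z)-Z(t,z)|\le D(t):=C\int_0^t\|\tilde E-E\|_\infty\,dt'.$$
Let $\delta<1/4$ and let $t$ be such that $D(t)\le\delta$. We apply \eqref{K2} with $\mu=f_0\,dz$. The only term that is not controlled by $\rho$ is
$$I=\int_{|X(t,z)-x|\le2\delta}|x-\tilde X(t,z)|^{-2}f_0(z)\,dz.$$
Let $G_\delta(z)^p$ be the average of $f_0^p$ over the ball $B(z,\delta)\subset\R^6$. By Minkowski's inequality applied to differences, $\|G_\delta\|_{s,p}\le C\|f_0\|_{s,p}$.

The map $\tilde Z(t)$ preserves measure and sends $B(z,\delta)$ into a ball of radius $C\delta$. Since $2p'<3$, the average of $|x-\tilde X|^{-2p'}$ over $B(z,\delta)$ is at most $C\delta^{-2p'}$. We write $I$ as an integral of averages over such balls and apply H\"older's inequality on each ball. This gives
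$$I\le C\delta^{-2}\int_{|X(t,z)-x|\le C\delta}G_\delta(z)\,dz\le C\delta\|\rho_{G_\delta}(t)\|_\infty,$$
where $\rho_{G_\delta}$ is defined with the flow $Z$. Hence
\begin{equation}\label{osgood}
\|(\tilde E-E)(t)\|_\infty\le C\delta\log(1/\delta)\big(1+\|\rho(t)\|_\infty\big)+C\delta\|\rho_{G_\delta}(t)\|_\infty.
\end{equation}
By Lemma~\ref{lem-max}, $\rho_{G_\delta}$ is bounded in $L^2(0,T;L^\infty)$, uniformly in $\delta$.

Suppose that $D\not\equiv0$. For large $k$, let $\tau_k$ be the first time at which $D=2^{-k}$. Integrating \eqref{osgood} with $\delta=2^{-k}$ gives
$$\frac12\le Ck\int_{\tau_{k+1}}^{\tau_k}(1+\|\rho\|_\infty)\,dt+C(\tau_k-\tau_{k+1})^{1/2}.$$
The last term tends to zero, so the integral is at least $1/(4Ck)$ for large $k$. This contradicts $\rho\in L^1(0,T;L^\infty)$. Thus $\tilde Z=Z$ and $\tilde f=f$.\qed

\section{Horseshoes generated by beams}\label{sec-horse}

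In this section we build the amplifier at unit scale. Let $S=\mathrm{diag}(2,-1,-1)$, let $e_1$ be the first basis vector, and let $Q(c,r)$ be the closed cube of center $c$ and half-side $r$.

We fix a small absolute constant $\kappa>0$. The constant implicit in $O(\kappa)$ never depends on $\kappa$. Let $M$ be a large integer. From now on, $C$ denotes absolute constants. It is essential that they are \emph{independent of $M$}.

Divide $Q(e_1,\kappa)$ into $M^3$ equal cubes, with centers $c_i$. For $0<\mu<1$, consider the disjoint union $\Omega_\mu:=\bigcup_iQ(c_i,\mu\kappa/M)$.

\subsection{The profile of the beams}

\begin{lemma}\label{lem-g}
There is a non-negative $g\in C_c^\infty(\R^3\times\{\frac12<|v|<2\})$ such that, setting
$$\varrho(y):=\int_\R\int_{\R^3} g(y+tv,v)\,dv\,dt,\qquad H:=K*\varrho-(K*\varrho)(0),$$
we have $|\na H|\le\kappa$ on $B(0,\frac12)$ and, for every $i$,
$$\|H-50MS(\cdot-c_i)\|_{C^1(Q(c_i,3\kappa/(4M)))}\le\kappa/2.$$
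\end{lemma}

Note that $\varrho$ is smooth and $O((1+|y|)^{-2})$, so $H$ is well defined and smooth.

\begin{proof}
Walsh's theorem (see \cite{Gar}) states that a function harmonic near a compact set with connected complement is a uniform limit of harmonic polynomials on that set. Since $S$ is trace-free, it applies to the function equal to $0$ near $\overline B(0,\frac35)$ and to $25M(y-c_i)\cdot S(y-c_i)$ near the $i$-th cube of $\Omega_{4/5}$. The convergence holds in $C^2$ on $B(0,\frac12)\cup\Omega_{3/4}$. It therefore suffices to approximate the gradient of any harmonic polynomial, in $C^1(B(0,2))$, by fields $K*\varrho$.

Let $(e,e',e'')$ be an orthonormal frame, let $\zeta=y\cdot e+iy\cdot e'$ and let $k\ge1$. First take for $g$ the non-negative measure $(1+\cos(k\psi-\psi_0))\,d\psi$ on the curve $\psi\mapsto(4\cos\psi\,e+4\sin\psi\,e',\,e'')$. Then $\varrho$ lives on a cylinder. For $|\zeta|<4$, the field $K*\varrho$ is the gradient of
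$$2\gamma\int_0^{2\pi}\log|\zeta-4e^{i\psi}|\,\big(1+\cos(k\psi-\psi_0)\big)\,d\psi=\mathrm{const}-\frac{2\pi\gamma}{k4^k}\,\mathrm{Re}\big(e^{-i\psi_0}\zeta^k\big).$$
Since $\psi_0$ is free, the non-negative combinations of these polynomials form a vector space. It is invariant under rotations, so by irreducibility it contains all homogeneous harmonic polynomials of degree $k$.

Finally, mollify $g$. The lines that carry $\varrho$ stay away from $B(0,3)$, so the fields converge in $C^1(B(0,2))$.
\end{proof}

\subsection{Traps}
Let $\eta\in(0,\kappa)$ be small, depending on $M$ and $H$. Fix a smooth $1$-periodic function $a\ge0$, of mean one, whose support is contained in $(1-\eta,1)+\mathbb Z$. We call the times at which $a\neq0$ the \emph{pulses}. For an integer $J\ge1$, a field $\mathsf F\in C([0,J];C^1_b(\R^3))$ is a \emph{trap} if
\begin{equation}\label{trap}
\mathsf F(\tau,0)=0,\qquad |\na\mathsf F(\tau,y)-a(\tau)\na H(y)|\le\eta\quad\text{for }|y|\le2.
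\end{equation}
Primes on functions of $\tau$ denote derivatives. The next lemma describes the difference of two trajectories over one period.

\begin{lemma}\label{lem-period}
Let $j$ be an integer and let $\xi''=B\xi+\phi$ on $[j,j+1]$, where the matrix $B$ satisfies $|B-50aMS|\le a+2\eta$. Set
$$\Xi_j:=|\xi(j)|+|\xi'(j)|+\sup_{[j,j+1]}|\phi|,\qquad d_j:=\xi(j)+\xi'(j)+\int_j^{j+1}(j+1-\tau)\phi\,d\tau.$$
Then $|\xi|\le C\Xi_j$ and $|\xi'|\le CM\Xi_j$ on $[j,j+1]$, and
$$|\xi'(j+1)-50MSd_j|\le C\Xi_j.$$
\end{lemma}

\begin{proof}
Because the pulse is at the end of the period, $\int_j^\tau(\tau-\tau_1)|B(\tau_1)|\,d\tau_1\le CM\eta$. We may assume that this is at most $1/M$. Taylor's formula then gives $|\xi|\le C\Xi_j$ on $[j,j+1]$, and $|\xi-d_j|\le C\Xi_j/M$ during the pulse. Integrating the equation once gives the other two bounds.
\end{proof}

Fix smooth cutoffs $\chi_0,\chi_1$ with values in $[0,1]$. The first equals $1$ on $Q(e_1,\kappa)$ and is supported in $Q(e_1,2\kappa)$. The second equals $1$ on $\Omega_{1/4}$ and is supported in $\Omega_{1/2}$. For a solution of $y''=\mathsf F(\tau,y)$, put $y_j=y(j)$ and $u_j=y(j)+y'(j)$, and define
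\begin{equation}\label{chi}
\chi\big(y(0),y'(0)\big):=\chi_0(y_0)\prod_{j=0}^{J-1}\chi_1(u_j).
\end{equation}

\begin{lemma}\label{lem-horse}
Let $\mathsf F$ be a trap. Every trajectory that starts in $\supp\chi$ satisfies $y\in Q(e_1,3\kappa)$ and $|y'|\le1$ on $[0,J]$, and $y\in\Omega_{5/8}$ during the pulses. Moreover,
$$\int_{\R^6}\chi\ge C^{-J}.$$
\end{lemma}

\begin{proof}
Suppose that $y_j\in Q(e_1,2\kappa)$ and $u_j\in Q(c_i,\kappa/(2M))$. On $[j,j+1]$, the trajectory is within $C_H\eta$ of $y_j+(\tau-j)(u_j-y_j)$, where $C_H$ depends only on $H$. For small $\eta$, it therefore lies in $Q(c_i,5\kappa/(8M))$ during the pulse, and
\begin{equation}\label{map}
y_{j+1}=u_j+R_j,\qquad u_{j+1}=2u_j-y_j+50MS(u_j-c_i)+\tilde R_j.
\end{equation}
Here $R_j,\tilde R_j$ are continuous functions of $(y_j,u_j)$, bounded by $\kappa$. In particular $y_{j+1}\in Q(e_1,2\kappa)$, and $y'=O(\kappa)$ on $[j,j+1]$. The first assertion follows by induction.

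For the second, we use the anti-integrable argument of Aubry and Abramovici \cite{AA}. Fix $y_0\in Q(e_1,\kappa)$ and an itinerary $(i_0,\dots,i_{J-1})$. Impose $u_J=e_1$ and rewrite \eqref{map} as
$$y_{j+1}=u_j+R_j,\qquad u_j=c_{i_j}+(50MS)^{-1}\big(u_{j+1}-2u_j+y_j-\tilde R_j\big).$$
Each coordinate of the last bracket has modulus at most $6\kappa$. So the right-hand sides define a continuous self-map of the set where $y_j\in Q(e_1,2\kappa)$ for $1\le j<J$ and $u_j\in Q(c_{i_j},\kappa/(8M))$ for $0\le j<J$. Brouwer's theorem gives a trajectory in this set.

As long as two trajectories share the same itinerary, their difference satisfies the hypothesis of Lemma~\ref{lem-period} with $\phi=0$. It thus grows by a factor at most $CM$ per period. Consequently, moving $u_0$ by less than $(CM)^{-J}$ keeps $u_j$ in $Q(c_{i_j},\kappa/(4M))$ for all $j<J$, and then $\chi=1$. For each $y_0$ we obtain $M^{3J}$ disjoint balls, whose total volume is at least $C^{-3J}$.
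\end{proof}

\section{The reference solution}\label{sec-ref}

We now build an exact solution that contains finitely many traps, each loaded with a packet. By Galilean invariance we may assume that $\bar f_0$ is supported in $\{|v|\ge1\}$.

\subsection{Parameters}
Set $\alpha=(1-\sigma)/100$ and $q=20/\alpha$. For $n\ge n_0$, define the size, the frequency and the height of level $n$, and an auxiliary radius, by
$$\ell_n=\exp\big(-(1+\alpha)^n\big),\qquad \la_n=e^{n^2},\qquad \eps_n=\ell_n^q,\qquad r_n=\la_n^2\ell_n.$$
Thus $\ell_{n+1}=\ell_n^{1+\alpha}$ and $\eps_{n+1}=\ell_n^{20}\eps_n$. Let $J_n$ be the least integer such that
\begin{equation}\label{defJ}
M^{J_n}\eps_{n+1}\ell_{n+1}^6\ell_n^{-3}\ge\ell_n^{-5\alpha/2}.
\end{equation}
Level $n$ is active on the time interval $I_n$, where
$$t_n=\sum_{k\ge n}J_k/\la_k,\qquad I_n=[t_{n+1},t_n],\qquad T=t_{n_0}.$$
On $I_n$ we use the variable $\tau=\la_n(t-t_{n+1})\in[0,J_n]$, and we set $a_n(t)=a(\tau)\mathbf 1_{I_n}(t)$.

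The order of the choices is $\sigma$, then $M$, then $g$, $\eta$ and $a$, and finally $n_0$, which is large. Constants $C_*$ may depend on $\bar f_0$ and on all of these except $n_0$. We write $o(1)$ for quantities that tend to zero as $n_0\to\infty$, uniformly in $n\ge n_0$ and in the number of levels. For instance $\la_nt_{n+1}=o(1)$ and $t_n\log(1/\ell_n)=o(1)$. We also have $J_{n+1}\le2J_n$ and
\begin{equation}\label{MJ}
\ell_n^{-23}\le\eps_nM^{J_n}\le\ell_n^{-24}.
\end{equation}

At level $n$, the notation $A\lessapprox B$ means $A\le C^{J_n}B$ with $C$ absolute, and $A\approx B$ means $A\lessapprox B\lessapprox A$. Since $J_n$ grows exponentially, $C_*$, $\la_{n+1}$, $1/t_n$ and $\log(1/\ell_n)$ are all $\lessapprox1$. Only finitely many absolute constants occur below. By \eqref{MJ}, we can choose $M$ so large that for each of them
\begin{equation}\label{loss}
C^{J_n}\le\ell_n^{-\alpha/10}.
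\end{equation}

\subsection{Admissible fields}
Fix $N>n_0$. Let $C_0\ge1$ be a constant, depending only on $\bar f_0$, to be chosen in Proposition~\ref{prop-ref}. A field $F\in C([t_{N+1},T];C_b^1(\R^3))$ is \emph{admissible} if, for $n_0\le n\le N$,
\begin{gather}
|F|\le C_0,\qquad|\na F|\le C_0+\la_n^3\mathbf 1_{|x|\le r_n}\quad\text{on }I_n,\label{A1}\\
\mathsf F_n(\tau,y):=\la_n^{-2}\ell_n^{-1}F(t,\ell_ny)\ \text{ is a trap on }[0,J_n].\label{A2}
\end{gather}
A trajectory is \emph{fast} if its speed is at least $1/4$ at some time. The next lemma says that fast particles hardly feel the traps.

\begin{lemma}\label{lem-fast}
Assume \eqref{A1}, with $2C_0$ in place of $C_0$, on an interval $[t_{N+1},t^*]$. The following holds on this interval.
\begin{enumerate}
\item If $X$ is fast and $\phi\ge0$ is non-increasing, then $\int\phi(|X(t)|)\,dt\le10\int_0^1\phi$. This uses only the bound on $|F|$.
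\item Along fast trajectories, $|D_zZ(t';t,z)|\le2$.
\item Let $R\ge1$ and $\ell>0$, and let $\Sigma$ be a set of times. The set of $v$ such that $\frac13\le|v|\le3$ and $|X(t';t,x,v)|\le R\ell$ for some $t'\in\Sigma$ has measure at most $C_R\,\ell^2/D^2$, where $D=\ell+|x|+\mathrm{dist}(t,\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Velocities vary by at most $2C_0T=o(1)$. So a fast trajectory spends a time at most $10r$ in any ball of radius $r$, which gives (1). It follows that
$$\int|\na F(t,X(t))|\,dt\le2C_0T+10\sum_n\la_n^3r_n=o(1).$$
This gives (2), and also $|D_vX(t';t,z)-(t'-t)I|\le\frac12|t'-t|$.

For (3) we may assume that $D\ge100R\ell$. The relevant times $t'$ then satisfy $|t'-t|\ge D/10$. Choose a maximal $\ell$-separated family $(t'_i)$ of such times. Each $v$ in our set satisfies $|X(t'_i;t,x,v)|\le(R+4)\ell$ for some $i$. Cover the shell by finitely many balls contained in $\{|v|\ge1/4\}$. On each ball, $v\mapsto X(t_i';t,x,v)$ expands distances by at least $\frac12|t'_i-t|$. The measure is therefore at most $C_R\sum_i\ell^3|t'_i-t|^{-3}\le C_R\,\ell^2/D^2$.
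\end{proof}

\subsection{Beams and packets}
To an admissible $F$ we associate
\begin{equation}\label{deff}
f=\bar f+\sum_{n=n_0}^Nb_n+\sum_{n=n_0}^{N+1}h_n.
\end{equation}
Each of these \emph{components} is a non-negative $C^1$ function transported by the flow of $F$. Its \emph{particles} are the trajectories in its support.

\smallskip
\noindent$\bullet$ The \emph{background} is defined by $\bar f(t_{N+1})=\bar f_0$.

\noindent$\bullet$ The \emph{beams} are
$$b_n(t,z)=\frac{\la_n^2}{\ell_n}\int a_n(t')\,g\Big(\frac{X(t';t,z)}{\ell_n},V(t';t,z)\Big)\,dt'.$$

\noindent$\bullet$ For $n\le N$, the \emph{packet} $h_n$ is defined by
$$h_n(t_{n+1},x,v)=\eps_n\,\chi\Big(\frac x{\ell_n},\frac v{\la_n\ell_n}\Big),$$
where $\chi$ is given by \eqref{chi} for the trap $\mathsf F_n$. The last packet is defined by $h_{N+1}(t_{N+1},z)=\eps_{N+1}\chi_*(z/\ell_{N+1})$, where $\chi_*$ is a fixed bump function supported in the unit ball.

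\smallskip
By Lemma~\ref{lem-horse}, the mass of $h_n$ satisfies
\begin{equation}\label{mass}
m_n\approx\eps_n\ell_n^6.
\end{equation}
The particles of the background and of the beams are fast. Lemma~\ref{lem-fast} gives
\begin{equation}\label{beam}
b_n\le C_*\la_n^2,\qquad|\na_zb_n|\le C_*\la_n^2/\ell_n,\qquad|\supp b_n(t)|\le C_*\ell_n^2.
\end{equation}
Set $D_n(t,x)=\ell_n+|x|+\mathrm{dist}(t,\supp a_n)$. For $r\le1/2$ we also have
\begin{equation}\label{beamrho}
\rho[b_n]\le C_*\la_n^2\frac{\ell_n^2}{D_n^2},\qquad\int_{|x'-x|\ge r}\frac{\rho[b_n](t,x')}{|x-x'|^3}\,dx'\le C_*\la_n^2\frac{\ell_n^2}{D_n^2}\log\frac1r.
\end{equation}
The first bound is Lemma~\ref{lem-fast}(3). For the second, note that $\rho[b_n]$ is supported in the unit ball. Use $D_n(t,x')\ge D_n(t,x)/2$ where $|x'-x|\le D_n(t,x)/2$, and $D_n(t,x')\ge|x'|$ elsewhere. Since $a$ vanishes near the integers, inactive beams are very dilute:
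\begin{equation}\label{dilute}
\ell_k/D_k\le C_*\la_k\ell_k\quad\text{on }I_n,\quad k\ne n.
\end{equation}

During $I_n$, the packet $h_n$ is described by Lemma~\ref{lem-horse}. The next lemma locates it at other times.

\begin{lemma}\label{lem-where}
Let $F$ be admissible and $n_0\le n\le N$.
\begin{enumerate}
\item For $t\le t_{n+1}$, the particles of $h_n$ lie in $\ell_nQ(e_1,4\kappa)$.
\item Let $|\ddot X-F(t,X)|\le\ell_n^2$ on $I_n$, with $|X|\le2\ell_{n+1}$ and $|\dot X|\le2\la_{n+1}\ell_{n+1}$ at time $t_{n+1}$. Then $|X|+|\dot X|\le\ell_n^{1+\alpha/2}$ on $I_n$. By induction, this holds for the particles of all the $h_k$, $k>n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k>n$, $t\in I_k$ and $|x|\le2\ell_n$. Since $F(t,0)=0$, we have $|F|\le2C_0\ell_n+\la_k^3r_k\le C_*\ell_n$. Going backwards from $t_{n+1}$, the speed stays below $2\la_n\ell_n$. The distance travelled is at most $2\la_nt_{n+1}\ell_n=o(1)\ell_n$.

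(2) As long as $y=X/\ell_n$ stays in $B(0,\frac12)$, we have $|y''|\le(a+1)|y|+\ell_n$. Gronwall's lemma gives $|y|+|y'|\lessapprox\ell_n^\alpha$, and we conclude by \eqref{loss}.
\end{proof}

In particular, a particle of $h_n$ stays outside $B(0,r_k)$ during $I_k$ for all $k>n$. Along it, $\int(1+|\na F|)\,dt\le C_*+\sum_{k\le n}\la_k^3t_k\le\la_n^3$. This gives the crude bound
\begin{equation}\label{crude}
\Lip h_n(t)\le\exp(2\la_n^3).
\end{equation}

\subsection{The self-consistent field}

\begin{proposition}\label{prop-ref}
There is an admissible $F$ such that the function \eqref{deff} satisfies $F=E[f]-E_0$, where $E_0(t):=E[f](t,0)$.
\end{proposition}

\begin{proof}
The admissible fields form a closed convex set. It is not empty: on $I_n$, take $\la_n^2\ell_na_n(t)(\psi H)(x/\ell_n)$, with $\psi$ a cutoff equal to $1$ on $B(0,2)$. We check that $F\mapsto E[f]-E_0$ maps this set into itself.

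By Lemma~\ref{lem-fast}(2), $\|E[\bar f]\|_{C^1}$ is bounded by a constant $\bar C$ that depends only on $\bar f_0$. We take $C_0=2\bar C+2$. By \eqref{K0}, \eqref{crude} and \eqref{K1} with $r=\exp(-\la_k^4)$, we have $\|E[h_k]\|_{C^1}\le C\la_k^4\eps_k$. By \eqref{K0}, \eqref{beam}, \eqref{beamrho} and \eqref{K1} with $r=\ell_k^3$,
$$|E[b_k]|\le C_*\la_k^2\ell_k^{2/3},\qquad|\na E[b_k]|\le C_*\la_k^2\log(1/\ell_k)\,\ell_k^2/D_k^2+\ell_k.$$
By \eqref{dilute}, the total contribution on $I_n$ of the components other than $\bar f$ and $b_n$ is $o(1)$ in $C^1$. Also $|\na E[b_n]|$ is at most $\la_n^3$ everywhere, and is $o(1)$ for $|x|\ge r_n$. This proves \eqref{A1}.

For \eqref{A2}, only $b_n$ matters. We have
$$\la_n^{-2}\rho[b_n](t,\ell_ny)=\iint a_n(t+\ell_nu)\,g\big(X/\ell_n,V\big)\,du\,dv,$$
with $(X,V)=Z(t+\ell_nu;t,\ell_ny,v)$. For bounded $y$, only bounded $u\in\R$ contribute. For these, $X/\ell_n=y+uv+o(1)$, $V=v+o(1)$ and $a_n(t+\ell_nu)=a_n(t)+o(1)$. Hence
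$$\la_n^{-2}\rho[b_n](t,\ell_ny)-a_n(t)\varrho(y)=o(1)$$
locally uniformly in $y$, and uniformly in $t$ and $F$. By \eqref{beam} and \eqref{beamrho}, this difference is $C_*$-Lipschitz in $y$ and bounded by $C_*(1+|y|)^{-2}$. By \eqref{K1}, the gradient of its Coulomb field is $o(1)$ on $B(0,2)$. This proves \eqref{A2}.

Finally, for fixed $N$, the densities $\rho[f]$ have uniformly bounded supports and are uniformly Lipschitz in $(t,x)$. They depend continuously on $F$ in the uniform norm, hence also in $C_tC_x^{1/2}$. So the map is continuous and has relatively compact image in $C_tC^1_b$. Schauder's theorem concludes the proof.
\end{proof}

From now on $F$, $f$ and $E_0$ are fixed. The function $f$ solves
\begin{equation}\label{VPacc}
\pa_tf+v\cdot\na_xf+\big(E[f]-E_0(t)\big)\cdot\na_vf=0.
\end{equation}
This is \eqref{VP} in an accelerated frame. If $\ddot x_0=E_0$ and $x_0=\dot x_0=0$ at time $t_{N+1}$, then $f\mapsto f(t,x-x_0(t),v-\dot x_0(t))$ transforms the solutions of \eqref{VPacc} into those of the Vlasov--Poisson system.

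\section{Amplification}\label{sec-amp}

\subsection{The perturbed solutions}
Let $W_n=[\ell_n^3,\ell_n^2]$. For $\vartheta\in W_{N+1}$, translate the packet $h_{N+1}(t_{N+1})$ by $\vartheta e_1$ in velocity, and leave the other components unchanged. Let $\tilde f$ be the solution of \eqref{VPacc} with this datum at time $t_{N+1}$, and with the same function $E_0$. The datum is non-negative and $C^1_c$. Hence $\tilde f$ is a classical solution on $[t_{N+1},T]$, and its flow $\tilde Z$ depends continuously on $\vartheta$ \cite{Pfa,LP,Rein}.

Each component $\varphi$ of $f$ has a counterpart $\tilde\varphi$ transported by $\tilde Z$, and each particle $X$ has a counterpart $\tilde X$. Set $e_\varphi=E[\tilde\varphi]-E[\varphi]$ and $e=\sum_\varphi e_\varphi$, so that the new force is $\tilde F=F+e$. The displacement $\xi=\tilde X-X$ satisfies
\begin{equation}\label{xi}
\ddot\xi=F(t,\tilde X)-F(t,X)+e(t,\tilde X).
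\end{equation}

The \emph{output} $\omega_n$ of level $n$ is the norm of the mean of $\dot\xi(t_n)$ with respect to the probability measure $h_n/m_n$. The \emph{spectators} at level $n$ are the background, all the beams, and the packets $h_k$ with $k<n$. We measure their displacement by
$$\beta_n(t):=\max\Big\{\sup_{\bar f,\ (b_k)_k}(|\xi|+|\dot\xi|)(t),\ \ \max_{k<n}\,\ell_k^3\sup_{h_k}(|\xi|+|\dot\xi|)(t)\Big\},$$
where the suprema are over the particles of the indicated components.

Writing $w=(w_1,w_\perp)\in\R\times\R^2$, let $\Gamma=\{|w_\perp|\le w_1\}$. The matrix $S$ maps $\Gamma$ into the narrower cone $\{2|w_\perp|\le w_1\}$, and $|w|\le|Sw|\le2|w|$. We propagate the following statement downwards in $n$.

\medskip
\noindent\fbox{\begin{minipage}{0.96\textwidth}
$\mathcal P(n)$: we have $\|e\|_\infty\le1$ on $[t_{N+1},t_n]$, and at time $t_n$:
\begin{itemize}
\item[(P1)] on $h_n$, the vectors $\dot\xi$ lie all in $\Gamma$ or all in $-\Gamma$, and $\la_n|\xi|\le|\dot\xi|\le\ell_n^{-\alpha/4}\omega_n$;
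\item[(P2)] $\beta_n\le\eps_n\ell_n^{7/2}\omega_n$;
\item[(P3)] on $h_{n-1}$ (if $n>n_0$), $\la_{n-1}|\xi|+|\dot\xi|\le m_n\omega_n/(\ell_{n-1}^3\la_{n-1}\la_n)$.
\end{itemize}
\end{minipage}}

\medskip
By construction, $\mathcal P(N+1)$ holds with $\omega_{N+1}=\vartheta$.

\subsection{From one level to the next}

\begin{proposition}\label{prop-amp}
Let $n_0\le n\le N$. Assume $\mathcal P(n+1)$ and $\omega_{n+1}\in W_{n+1}$. Then $\mathcal P(n)$ holds and
\begin{equation}\label{gain}
\omega_n\approx\ell_n^{-5\alpha/2}\omega_{n+1}.
\end{equation}
Moreover, on $I_n$ we have $\|e\|_\infty\le\eps_n$ and
\begin{equation}\label{small}
|\xi|+|\dot\xi|\le\eps_n\ \text{ on the spectators},\qquad|\xi|+|\dot\xi|\le\min(M^\tau\eps_n,\ell_n^{3/2})\ \text{ on }h_n.
\end{equation}
\end{proposition}

\begin{proof}
Set
$$\fs:=\frac{m_{n+1}\omega_{n+1}}{\la_n^3\ell_n^3},\qquad\nu(t):=\eps_n\ell_n^3M^\tau\fs,\qquad\fb(t):=\ell_n^{1/3}\fs+\ell_n^{2/3}\nu(t).$$
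The number $\fs$ will be the displacement that $h_{n+1}$ imparts to $h_n$ during the first period. By \eqref{defJ}, \eqref{MJ} and \eqref{mass},
\begin{gather}
\fs\approx\eps_{n+1}\ell_n^{3+6\alpha}\omega_{n+1},\qquad M^{J_n}\fs\approx\ell_n^{-5\alpha/2}\omega_{n+1}\le\ell_n^{2-\alpha/2},\label{s1}\\
\fs\le\ell_n^{20}\nu(t_n),\qquad\ell_n^{-1}\eps_{n+2}\le\fb\le\eps_n\ell_n^5.\label{s2}
\end{gather}
We argue by continuity. Assume that on $[t_{n+1},t^*]\subset I_n$,
\begin{equation}\label{boot}
\begin{gathered}
\|e\|_\infty\le1,\qquad\beta_n\le\fb,\\
|\xi|+|\dot\xi|\le\ell_n^{-\alpha}\omega_{n+1}\ \text{ on }h_{n+1},\qquad|\xi|+|\dot\xi|\le\ell_n^{-\alpha}M^\tau\fs\ \text{ on }h_n.
\end{gathered}
\end{equation}
By $\mathcal P(n+1)$, this is true for $t^*=t_{n+1}$. More precisely, at that time
\begin{equation}\label{init}
\beta_n\le\beta_{n+1}\le\ell_n^{2/5}\fs,\qquad|\xi|+|\xi'|\le(\la_n/\la_{n+1})\fs=o(1)\fs\ \text{ on }h_n.
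\end{equation}
By \eqref{s1} and \eqref{s2}, the bounds \eqref{boot} imply \eqref{small}. Steps 1 to 4 show that all the inequalities in \eqref{boot} are strict, so that they hold on all of $I_n$.

\smallskip
\emph{Step 1: the fields.} Let $\langle x\rangle=1+|x|/\ell_n$ and $e_*=e-e_{h_n}-e_{h_{n+1}}$. We claim that
\begin{gather}
|e_*|\le C_*\log(1/\ell_n)\,\fb\,\big(1+\la_n^2\langle x\rangle^{-2/3}\big),\label{e1}\\
|e_{h_n}|\lessapprox\ell_n^{-\alpha}\nu\,\langle x\rangle^{-3},\qquad|e_{h_{n+1}}|\lessapprox\ell_n^{-7\alpha}\fs\,\langle x\rangle^{-3}.\label{e2}
\end{gather}
Since $|\tilde F|\le2C_0$, all velocities have changed by $o(1)$ since time $t_{N+1}$. So the perturbed background has density at most $C_*$, while $\rho[\tilde b_k]\le C_*\la_k^2$ and $\rho[\tilde h_k]\le C\eps_k$.

We apply \eqref{K2}--\eqref{K3} to each spectator, with $\delta=\fb$ for the background and the beams, and $\delta=\ell_k^{-3}\fb$ for $h_k$. By \eqref{s2}, $\log(1/\delta)\le C_*\log(1/\ell_n)$. Using \eqref{beamrho} and \eqref{dilute}, each contribution is at most $C_*\log(1/\ell_n)\fb$ times the following factor:
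$$1\ \text{ for }\bar f,\qquad\la_n^2\langle x\rangle^{-2/3}\ \text{ for }b_n,\qquad\ell_k^{1/2}\ \text{ for }b_k\ (k\ne n),\qquad\eps_k\ell_k^{-3}\ \text{ for }h_k.$$
By \eqref{K0}, the packets $h_k$ with $k\ge n+2$ contribute at most $C\eps_{n+2}\le\fb$ in total, however they are displaced. This proves \eqref{e1}.

The packets $h_n$, $h_{n+1}$ and their counterparts are supported in $\{|x|\le2\ell_n,\ |v|\le2\la_n\ell_n\}$. Their densities are thus $\lessapprox\eps_n\ell_n^3$ and $\lessapprox\eps_{n+1}\ell_n^3$ respectively. So \eqref{e2} follows from \eqref{K2}--\eqref{K3}, \eqref{boot} and \eqref{s1}. In particular, $\|e\|_\infty\le\eps_n$.

\smallskip
\emph{Step 2: the spectators.} For a particle of the background or of a beam, \eqref{xi} gives
$$|\ddot\xi|\le(C_0+\la_n^3\mathbf 1_{|X|\le2r_n})\,\fb+|e(t,\tilde X)|.$$
We apply Lemma~\ref{lem-fast}(1) to $X$ and $\tilde X$. Since $\fb$ and $\nu$ are increasing, we get
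$$\int_{t_{n+1}}^t|\ddot\xi|\le o(1)\fb(t)+C^{J_n}\ell_n^{1-7\alpha}\big(\fs+\nu(t)\big)=o(1)\fb(t).$$
A particle of $h_k$, $k<n$, stays with its counterpart in $\ell_kQ(e_1,5\kappa)$. There $|\na F|\le C_0$ and $\la_n^2\langle x\rangle^{-2/3}\le1$. Hence
$$\ell_k^3|\ddot\xi|\le C_*\log(1/\ell_n)\fb+C^{J_n}\ell_n^{3-7\alpha}(\fs+\nu),$$
and the time integral is again $o(1)\fb(t)$. Together with \eqref{init}, this gives $\beta_n=o(1)\fb$.

\smallskip
\emph{Step 3: the dipole created by $h_{n+1}$.} In the variable $\tau$, equation \eqref{xi} reads
\begin{equation}\label{xitau}
\xi''=B\xi+\phi,\qquad B=\int_0^1\na\mathsf F_n\Big(\tau,\frac{X+\theta\xi}{\ell_n}\Big)d\theta,\qquad\phi=\la_n^{-2}e(t,\tilde X).
\end{equation}
Consider a particle of $h_{n+1}$ and put $w=\dot\xi(t_{n+1})$. By Lemma~\ref{lem-where}(2) and \eqref{boot}, $|X|$ and $|\tilde X|$ are $o(1)\ell_n$, so $|B|\le\kappa a+\eta$. Moreover $|\phi|\le\eps_n=o(1)\omega_{n+1}/\la_n$. At $\tau=0$ we have $\xi'=w/\la_n$ and, by (P1), $|\xi|=o(1)|w|/\la_n$. Gronwall's lemma gives
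\begin{gather*}
|\xi|+|\xi'|\le C^{1+\tau}(|w|+\omega_{n+1})/\la_n,\\
\xi=\tau w/\la_n+O(\kappa)(|w|+\omega_{n+1})/\la_n\quad\text{for }\tau\le1.
\end{gather*}
Since $|w|\le\ell_{n+1}^{-\alpha/4}\omega_{n+1}$, the first line improves \eqref{boot} on $h_{n+1}$.

By (P1), the mean of $w$ is $\omega_{n+1}\mathbf u$ for a unit vector $\mathbf u\in\pm\Gamma$, and the mean of $|w|$ is at most $\sqrt2\,\omega_{n+1}$. For $x\in\ell_nQ(e_1,4\kappa)$ and $|x'|=o(1)\ell_n$, we have $\na K(x-x')=-\gamma\ell_n^{-3}(S+O(\kappa))$. For such $x$, it follows that
\begin{equation}\label{signal}
\la_n^{-2}|e_{h_{n+1}}|\le C^{1+\tau}\fs,\qquad\la_n^{-2}e_{h_{n+1}}=\gamma\tau\fs\,S\mathbf u+O(\kappa)\fs\quad\text{for }\tau\le1.
\end{equation}

\smallskip
\emph{Step 4: the amplification of $h_n$.} Consider a particle of $h_n$. By Lemma~\ref{lem-horse} and \eqref{small}, the segment $[X,\tilde X]$ lies in $\ell_nQ(e_1,4\kappa)$, and it lies in $\ell_n\Omega_{3/4}$ during the pulses. So Lemma~\ref{lem-period} applies to \eqref{xitau}. (After $t^*$, we may extend this linear equation by $B=50aMS$ and $\phi=0$.) By \eqref{e1} and \eqref{e2},
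\begin{equation}\label{noise}
|e_*|+|e_{h_n}|\le\ell_n^{1/4}M^\tau\fs.
\end{equation}
Since $M\ge C$ and $\ell_n^{1/4}M^2\le1$, the bounds \eqref{signal} and \eqref{noise} give
\begin{equation}\label{forcing}
\sup_{\tau\le j+2}|\phi|\le CM^j\fs\qquad(j\ge0).
\end{equation}
With \eqref{init}, we obtain $\Xi_0\le C\fs$ and $\Xi_{j+1}\le CM\Xi_j+CM^j\fs$. Hence $|\xi|+|\dot\xi|\lessapprox M^\tau\fs$. This improves the last inequality in \eqref{boot}, so we can take $t^*=t_n$.

We now prove the lower bound. By \eqref{init}, \eqref{signal} and \eqref{noise},
$$d_0=\tfrac16\gamma\fs\,S\mathbf u+O(\kappa)\fs.$$
As $\kappa$ is small, $d_0$ lies in one of the cones $\pm\Gamma$, which is the same for all particles; call it $\Gamma'$. For an absolute constant $C_1\ge2$, the following therefore holds for $j=0$:
\begin{equation}\label{cone}
d_j\in\Gamma',\qquad\Xi_j\le C_1|d_j|,\qquad M^j\fs\le C_1|d_j|.
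\end{equation}
Assume \eqref{cone}. By Lemma~\ref{lem-period} and \eqref{forcing}, we have $|\xi|\le C|d_j|$ on $[j,j+1]$. Moreover $\xi'(j+1)$, and also $d_{j+1}$ if $j+1<J_n$, are within $C|d_j|$ of $50MSd_j$. As $M$ is large, these vectors lie in $\Gamma'$ and have norm at least $M|d_j|$, and $\Xi_{j+1}\le2|d_{j+1}|$. So \eqref{cone} holds for all $j<J_n$. For every particle of $h_n$, we conclude that
\begin{equation}\label{out}
\dot\xi(t_n)\in\Gamma',\qquad|\dot\xi(t_n)|\approx M^{J_n}\fs,\qquad\la_n\sup_{I_n}|\xi|\le|\dot\xi(t_n)|.
\end{equation}

\smallskip
\emph{Step 5: conclusion.} By \eqref{out}, $\omega_n\approx M^{J_n}\fs$. This gives \eqref{gain} and (P1). It also gives $\nu(t_n)\approx\eps_n\ell_n^3\omega_n$. Since $\fb(t_n)\le2\ell_n^{2/3}\nu(t_n)$ by \eqref{s2}, we obtain (P2).

For (P3), let $\fa=m_n\omega_n/(\ell_{n-1}^3\la_n)$. By \eqref{mass}, $\ell_n^{3\alpha}\nu(t_n)\lessapprox\fa$. Consider a particle of $h_{n-1}$ during $I_n$. It is at distance at least $\ell_{n-1}/2$ from $B(0,2\ell_n)$, as is its counterpart. So \eqref{out} gives $|e_{h_n}(t,\tilde X)|\le C\fa$. By Step 1 and \eqref{s2}, the rest of $e$ is $\lessapprox\ell_n^{2/3}\nu(t_n)$, hence at most $\fa$. At time $t_{n+1}$, \eqref{init} and \eqref{s2} give $|\xi|+|\dot\xi|\le\ell_n^{-3}\fs\le t_n^2\fa$. Since $|\na F|\le C_0$ near the particle, \eqref{xi} yields $|\dot\xi(t_n)|\le Ct_n\fa$ and $|\xi(t_n)|\le Ct_n^2\fa$. As $\la_{n-1}t_n=o(1)$, this proves (P3).
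\end{proof}

\subsection{Shooting}

\begin{lemma}\label{lem-shoot}
For every $\omega\in W_{n_0}$, there is $\vartheta\in W_{N+1}$ such that $\omega_{n_0}=\omega$, and such that $\mathcal P(n)$ holds with $\omega_n\in W_n$ for all $n_0\le n\le N+1$.
\end{lemma}

\begin{proof}
We construct nested compact intervals $\Theta_n$ of parameters, on which $\mathcal P(n)$ holds, and which $\omega_n$ maps onto $W_n$. Take $\Theta_{N+1}=W_{N+1}$. Given $\Theta_{n+1}$, Proposition~\ref{prop-amp} applies on all of it. By \eqref{gain} and \eqref{loss},
$$\omega_{n+1}=\ell_{n+1}^3\ \Rightarrow\ \omega_n\le\ell_n^{3+2\alpha/5},\qquad\omega_{n+1}=\ell_{n+1}^2\ \Rightarrow\ \omega_n\ge\ell_n^{2-2\alpha/5}.$$
Since $\omega_n$ is continuous in $\vartheta$, it maps some compact subinterval $\Theta_n$ onto $W_n$.
\end{proof}

\section{Propagation of regularity}\label{sec-reg}

Let $\vartheta$ be given by Lemma~\ref{lem-shoot}. We show that the gradient of $\tilde h_n$ is bounded by a \emph{fixed} power of $1/\ell_n$, whereas its height is $\ell_n^q$ with $q$ large.

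\begin{proposition}\label{prop-reg}
On $[t_{N+1},T]$, the perturbed background is $C_*$-Lipschitz, the $\tilde b_n$ satisfy \eqref{beam}, and $\Lip\tilde h_n(t)\le\ell_n^{-80}$. On $I_k$, both $\rho[\tilde f]$ and $\na\tilde F$ are bounded by $C_*\la_k^3$.
\end{proposition}

\begin{proof}
\emph{Step 1: the reference packets.} Let $n\le N$, and let $U(t',t)$ be the linearized flow along a particle of $h_n$. Extend $\tau$ by $\tau(t)=0$ for $t\le t_{n+1}$. Since $\na F$ is symmetric, $U$ is symplectic and has the same norm as its inverse. By Lemmas~\ref{lem-period}, \ref{lem-horse} and~\ref{lem-where}(1),
\begin{equation}\label{U}
|U(t',t)|\lessapprox M^{|\tau(t')-\tau(t)|},\qquad t,t'\le t_n.
\end{equation}
The function $h_n(t)$ is $\eps_n$ times a product of $J_n+1$ cutoffs evaluated along the flow, and each cutoff has gradient at most $C_*/\ell_n$. By \eqref{MJ}, $\Lip h_n(t)\le\ell_n^{-26}$ for $t\le t_n$.

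\smallskip
\emph{Step 2: comparison of the gradients of the forces.} We claim that for $t\in I_k$ and $|\tilde x-x|\le1$,
\begin{equation}\label{grad}
|\na\tilde F(t,\tilde x)-\na F(t,x)|\le\ell_k^{-27}\Delta,\qquad\Delta:=|\tilde x-x|+\eps_k.
\end{equation}
For $\tilde x=x$, this gives $\|\na e\|_\infty\le\ell_k^{q-27}<1$. At time $t_{N+1}$ we have $\|\na e\|_\infty=o(1)$, since only $h_{N+1}$ has been changed. By continuity, we may thus assume that $\|\na e\|_\infty\le1$ up to time $t$. Then Lemma~\ref{lem-fast} applies to $\tilde F$. It gives the stated bounds on the perturbed background and beams. As in \eqref{crude}, and using \eqref{small}, we also get $\Lip\tilde h_m(t)\le\exp(4\la_m^3)$ for all $m$.

If $\varphi$ is a spectator at level $k$, then
$$\|\tilde\varphi(t)-\varphi(t)\|_\infty\le2\eps_k\Lip\varphi(t).$$
Indeed, on $\supp\tilde\varphi(t)$ this follows from \eqref{small}, without the factor $2$. Any other point of $\supp\varphi(t)$ is within $\eps_k$ of the boundary of $\supp\tilde\varphi(t)$, where $\tilde\varphi$ vanishes.

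For each component $\varphi$, let $\rho_\varphi^*=\rho[\tilde\varphi](t,\cdot+\tilde x-x)-\rho[\varphi](t)$. There are three cases.
\begin{itemize}
\item For the background, the beams $b_m$ with $m\le k$, and the packets $h_m$ with $m<k$, we get $\|\rho_\varphi^*\|_\infty\le C_*\ell_k^{-26}\Delta$ from \eqref{beam} and Step 1.
\item Let $\varphi=b_m$ with $m>k$. By \eqref{small}, the particles of $\tilde b_m$ have passed within $C_*\ell_m$ of the origin at a time in $\supp a_m$. By Lemma~\ref{lem-fast}(3) and \eqref{dilute}, the velocity sections of the supports of $b_m$ and $\tilde b_m$ have measure at most $C_*\la_m^2\ell_m^2$. With \eqref{beam}, this gives $\|\rho_\varphi^*\|_\infty\le\ell_m^{1/2}\Delta$.
\item For $h_m$ with $m\ge k$, simply $\|\rho^*_\varphi\|_\infty\le C\eps_m$.
\end{itemize}
Put $m'=\max(m,k)$, and $m'=k$ for the background. By \eqref{K1} with $r=\exp(-\la_{m'}^4)$,
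$$\|\na(K*\rho_\varphi^*)\|_\infty\le C_*\la_{m'}^4\|\rho_\varphi^*\|_\infty+\eps_{m'}.$$
Summing over the components proves \eqref{grad}. Taking $\tilde x=x$ in these estimates also gives the stated bounds on $\rho[\tilde f]$ and $\na\tilde F$.

\smallskip
\emph{Step 3: the perturbed packets up to time $t_n$.} Let $n\le N$, and let $\tilde U$ be the linearized flow of $\tilde F$ along the counterpart of a particle of $h_n$. By \eqref{small} and $\|\na e\|_\infty\le1$, it also satisfies \eqref{U}.

The cutoffs that make up $\tilde h_n(t,z)$ are evaluated at $Z(t';t_{N+1},\tilde Z(t_{N+1};t,z))$, with $t'\in I_n$. Let $A$ and $\tilde A$ be the generators of $U$ and $\tilde U$. By Duhamel's formula, the differential of this map is
$$U(t',t_{N+1})\tilde U(t_{N+1},t)=U(t',t)-\int_{t_{N+1}}^tU(t',t'')\,(\tilde A-A)(t'')\,\tilde U(t'',t)\,dt''.$$
We apply \eqref{grad} and \eqref{small} on each $I_k$, $k\ge n$. This gives
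$$|(\tilde A-A)(t'')|\le2\ell_n^{-27}\eps_nM^{\tau(t'')}.$$
For $t\le t_n$, the integrand is therefore
$$\lessapprox M^{J_n}\cdot\ell_n^{-27}\eps_nM^{\tau(t'')}\cdot M^{\tau(t)-\tau(t'')}\le\ell_n^{-51}M^{J_n},$$
by \eqref{MJ}. Hence $\Lip\tilde h_n(t)\lessapprox\eps_n\ell_n^{-52}M^{J_n}$, and so $\Lip\tilde h_n(t)\le\ell_n^{-77}$ for $t\le t_n$. This bound is trivially true for $n=N+1$.

\smallskip
\emph{Step 4: later times.} Let $k<n$. On $I_k$, Lemma~\ref{lem-where}(2) applies to the particles of $\tilde h_n$, because $\|e\|_\infty\le\eps_k$. Along them, $|\na\tilde F|\le\la_k^2(a_k+1)$. By Gronwall's lemma in the variable $\tau$ and \eqref{loss}, the Lipschitz constant of $\tilde h_n$ grows by a factor at most $\ell_k^{-\alpha}$ over $I_k$. Since $\prod_{k<n}\ell_k^{-\alpha}\le\ell_n^{-1}$, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec-end}

Denote by $f^N$ the reference solution with $N$ levels. For $\omega\in W_{n_0}$, denote by $\tilde f^{N,\omega}$ the perturbed solution given by Lemma~\ref{lem-shoot}. Extend both to $[0,t_{N+1}]$ as constant in time, and extend the frame $x_0^N$ by zero.

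\subsection{Uniform bounds}
Let $(s,p)\in\mathcal E_\sigma$. By Proposition~\ref{prop-reg} and interpolation,
$$\|\tilde b_n(t)\|_{W^{s,p}}\le C_*\la_n^2\ell_n^{2/p-s},\qquad\|\tilde h_n(t)\|_{W^{s,p}}\le C_*\eps_n^{1-s}\ell_n^{-80s}\le C_*\ell_n,$$
where $C_*$ may now depend on $(s,p)$, and where we used $q(1-\sigma)=2000$. Both bounds are summable in $n$. So $\tilde f^{N,\omega}$ is bounded in $L^\infty(0,T;W^{s,p})$, uniformly in $N$ and $\omega$. In the same way,
\begin{equation}\label{close}
\|f^N(0)-\bar f_0\|_{W^{s,p}}=o(1).
\end{equation}
The supports lie in a fixed compact set, and $\pa_t\tilde f^{N,\omega}$ is bounded in $L^\infty(0,T;H^{-1})$. Since $s$ can always be increased slightly within $\mathcal E_\sigma$, Ascoli's theorem shows that the family is relatively compact in $C([0,T];W^{s,p})$ for every $(s,p)\in\mathcal E_\sigma$. This includes $C([0,T];L^r)$ for every $r<\infty$.

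\subsection{Passage to the limit}
We first choose a subsequence of $N$, \emph{independent of $\omega$}, along which:
\begin{itemize}
\item $f^N(0)$ converges to some $f_0\in\Lc$;
\item $x_0^N$ converges in $C^1$ to some $x_0$;
\item the mass $m_{n_0}$ and the momentum $\int v\,h_{n_0}(T)\,dz$ converge, to $m$ and $\Pi$.
\end{itemize}
By \eqref{mass}, $m>0$. For each $\omega$, let $\tilde f^\omega$ be a limit of $\tilde f^{N,\omega}$ along a further subsequence. Since $\|\tilde f^{N,\omega}(0)-f^N(0)\|_\infty\le C\eps_{N+1}$, we have $\tilde f^\omega(0)=f_0$. The fields $E[\tilde f^{N,\omega}]$ converge uniformly. Therefore
$$f^\omega(t,x,v):=\tilde f^\omega\big(t,x-x_0(t),v-\dot x_0(t)\big)$$
is a solution of \eqref{VP} with datum $f_0$, and it belongs to $C([0,T];W^{s,p})$ for all $(s,p)\in\mathcal E_\sigma$. By Proposition~\ref{prop-reg}, its density and the gradient of its field are bounded on $[t_0,T]\times\R^3$ for every $t_0>0$.

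\subsection{The solutions are distinct}
At time $T$, the packet $\tilde h_{n_0}$ is supported in $\{|x|\ge\ell_{n_0}/2,\ |v|\le1/10\}$. The other packets are supported in $\{|x|\le\ell_{n_0}/4\}$, by Lemma~\ref{lem-where}(2). The background and the beams are supported in $\{|v|\ge1/4\}$. So there is a continuous cutoff $\Psi$, independent of $N$ and $\omega$, such that $\Psi\tilde f^{N,\omega}(T)=\tilde h_{n_0}(T)$. Passing to the limit in the identity $\omega_{n_0}=\omega$ gives
$$\Big|\int v\,\Psi\,\tilde f^\omega(T)\,dz-\Pi\Big|=m\,\omega.$$
Hence the functions $f^\omega(T)$, $\omega\in W_{n_0}$, are pairwise distinct.

Loeper's theorem \cite{Loe} states that a weak solution with bounded density is determined by its initial value. If two of our solutions agreed at a time $t_0>0$, they would therefore agree at time $T$. So they differ at every positive time.

Finally, by \eqref{close}, $f_0\to\bar f_0$ in $W^{s,p}$ as $n_0\to\infty$, for all $(s,p)\in\mathcal E_\sigma$. This proves Theorem~\ref{thm1}.\qed

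\begin{thebibliography}{99}

\bibitem{AA} S. Aubry and G. Abramovici, Chaotic trajectories in the standard map. The concept of anti-integrability, \emph{Physica D} 43 (1990), 199--219.

\bibitem{BEH} A. Baradat, L. Ertzbischoff and D. Han-Kwan, Multiphasic formulation of Vlasov equations and applications, arXiv:2609.12659.

\bibitem{CJNT} K. Chen, I.-J. Jeong, Q.-H. Nguyen and S. Tae, Discontinuity of the Vlasov--Poisson flow in $L^p_xL^\infty_v$, arXiv:2609.20682.

\bibitem{Cor} A. C\'ordoba, The Kakeya maximal function and the spherical summation multipliers, \emph{Amer. J. Math.} 99 (1977), 1--22.

\bibitem{CISS} G. Crippa, M. Inversi, C. Saffirio and G. Stefani, Existence and stability of weak solutions of the Vlasov--Poisson system in localized Yudovich spaces, arXiv:2306.00523.

\bibitem{DPL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989), 511--547.

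\bibitem{Gar} S. J. Gardiner, \emph{Harmonic approximation}, London Math. Soc. Lecture Note Ser. 221, Cambridge University Press, 1995.

\bibitem{Gl} O. Glass, On the controllability of the Vlasov--Poisson system, \emph{J. Differential Equations} 195 (2003), 332--379.

\bibitem{HK} D. Han-Kwan, On propagation of higher space regularity for non-linear Vlasov equations, \emph{Anal. PDE} 12 (2019), 189--244.

\bibitem{HJ} M. Hauray and P.-E. Jabin, $N$-particles approximation of the Vlasov equations with singular potential, \emph{Arch. Ration. Mech. Anal.} 183 (2007), 489--524.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations, arXiv:2611.06117.

\bibitem{HWX} F. Huang, J. Wu and H. Xiong, Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system, arXiv:2612.09784.

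\bibitem{Ia} M. Iacobelli, Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation, arXiv:2610.31629.

\bibitem{JT} I.-J. Jeong and S. Tae, Low regularity Sobolev well-posedness for Vlasov--Poisson, arXiv:2510.02112.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991), 415--430.

\bibitem{Loe} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006), 68--79.

\bibitem{Miot} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system, \emph{Comm. Math. Phys.} 346 (2016), 469--482.

\bibitem{Ng} Q.-H. Nguyen, Local well-posedness for Vlasov--Poisson with $L^{d+}$ initial density and fractional velocity regularity, arXiv:2607.24400.

\bibitem{Pfa} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992), 281--303.

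\bibitem{Rein} G. Rein, Collisionless kinetic equations from astrophysics: the Vlasov--Poisson system, in \emph{Handbook of differential equations: evolutionary equations}, Vol. III, Elsevier, 2007, 383--476.

\bibitem{Rob} R. Robert, Unicit\'e de la solution faible \`a support compact de l'\'equation de Vlasov--Poisson, \emph{C. R. Acad. Sci. Paris S\'er. I} 324 (1997), 873--877.

\bibitem{Tae} S. Tae, Well-posedness for Vlasov--Poisson on low regularity $H^{s,p}$ spaces in all dimensions, arXiv:2606.15281.

\end{thebibliography}

\end{document}
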